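# Random partitions and the threshold singularities of the Lieb–Liniger gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the dynamical structure factor and the spectral function of the Lieb–Liniger Bose gas at zero temperature, near the edge of their support. For every coupling $c>0$ and all but finitely many momenta between $0$ and twice the Fermi momentum, we prove the power law predicted by Imambekov and Glazman, in frequency-integrated form and with a positive, finite amplitude. The eigenstates are labelled by highest weights of a unitary group. Adapting an idea of Lemoine and Maïda, we show that the weights close to the threshold are couplings of two partitions through a fundamental weight, and that the two partitions decouple asymptotically. No convergence hypothesis is made on the form factor series.

## 1. Introduction

Gapless quantum systems in one dimension are classically described by Luttinger liquid theory [Hal], in which the dispersion relation is linear. At a fixed nonzero momentum this description breaks down. The response functions are then expected to have power-law singularities at the edge of their support, with exponents that depend on the momentum. This is the central prediction of *nonlinear* Luttinger liquid theory [ISG], and we prove it here for the Lieb–Liniger gas.

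Fix $c>0$ and consider, for $n$ bosons on a circle of length $N$, the Hamiltonian [LL]
$$H_n=-\sum_a\partial_{x_a}^2+2c\sum_{a<a'}\delta(x_a-x_{a'}).$$
Let $\Psi$ be the normalised ground state of $H_N$. By scaling, unit density is no restriction. Throughout, $\kappa\in\{-1,0,1\}$ and $n=N+\kappa$. With $\psi$ the Bose field, put $O_{-1}=\psi(0)$, $O_0=\psi^\dagger(0)\psi(0)$ and $O_1=\psi^\dagger(0)$.

The operator $H_n$ has an orthonormal eigenbasis $(\Psi_s)$ indexed by the highest weights of $\mathrm U(n)$, which we write in nondecreasing order: $s=(s_1\le\dots\le s_n)\in\mathbb Z^n$. The state $\Psi_s$ has momentum $\frac{2\pi}N\sum s_a$ and energy $E(s)$, and $s=0$ is the ground state. Our main object is
$$S_N(r,\omega)=N\sum_{s:\ \sum s_a=r,\ E(s)-E(0)\le\omega}|\mathcal F(s)|^2,\qquad \mathcal F(s)=\langle\Psi_s,O_\kappa\Psi\rangle .$$
Up to normalisation, this is the response at momentum $2\pi r/N$, integrated up to the frequency $\omega$. The case $\kappa=0$ gives the dynamical structure factor, and $\kappa=\pm1$ give the particle and hole parts of the spectral function.

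The prediction is expressed through linear integral equations. Set
$$\vartheta(x)=2\arctan\frac xc,\qquad Tf(x)=\frac1{2\pi}\int_{-Q}^Q\vartheta'(x-y)f(y)\,dy .$$
Since $\|T\|<1$ on $C[-Q,Q]$, we can define $Z$, $Z_1$ and $\varphi_h$ by
$$Z-TZ=1,\qquad Z_1-TZ_1=x,\qquad \varphi_h-T\varphi_h=\frac{\pi+\vartheta(x-h)}{2\pi}.$$
These equations also extend the three functions holomorphically to a strip around $\mathbb R$. The number $Q>0$ is fixed by $\int_{-Q}^QZ=2\pi$ [LL], and $K=Z(Q)^2$ is the Luttinger parameter. For $k\in(0,2\pi)$, define $h\in(-Q,Q)$ by $k=\int_h^QZ$, and put
$$\varepsilon(k)=2\int_h^QZ_1,\qquad \nu_\pm=\frac{1+\kappa}{2\sqrt K}\pm\varphi_h(\pm Q),\qquad \gamma=\nu_+^2+\nu_-^2. \tag{1.1}$$
The function $\varepsilon$ is Lieb's type II dispersion relation [Lie]. Imambekov and Glazman [IG] predicted that, in infinite volume, the response at momentum $k$ behaves like $(\omega-\varepsilon(k))^{\gamma-1}$ as $\omega\downarrow\varepsilon(k)$.

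### 1.1. Coupling of two partitions

Lemoine and Maïda [LM] analyse a Gaussian measure on highest weights in three steps. They encode a weight by two partitions and an integer, they control the partitions through a lower bound on the Casimir number, and they show that the coupling between the partitions vanishes in large rank.

We follow the same plan, with the constant weight replaced by the fundamental weight $\mathbf e_r=(0,\dots,0,1,\dots,1)$, which has $r$ ones. For two partitions $\alpha,\beta$, set
$$s(\alpha,\beta)=\mathbf e_{r-|\alpha|+|\beta|}+(-\beta_1,-\beta_2,\dots,0,\dots,0,\dots,\alpha_2,\alpha_1).$$
Proposition 3.2 shows that every weight near the threshold has this form. The total contribution of the pairs of given sizes then factorises. Write $b_m(t)=t(t+1)\cdots(t+m-1)/m!$.

**Theorem 1.1.** *For each $c>0$ and $\kappa$, there is a finite set $\mathcal X\subset(0,2\pi)$ with the following property. If $k\in(0,2\pi)\setminus\mathcal X$, then $\nu_\pm\notin\mathbb Z$, and there is $A\in(0,\infty)$ such that, as $\delta\to0$,*
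$$\sum_{|\alpha|=m,\ |\beta|=m'}|\mathcal F(s(\alpha,\beta))|^2=(A+o(1))\,\frac{b_m(\nu_+^2)\,b_{m'}(\nu_-^2)}{N^{1+\gamma}}\Big(\frac{(m+1)(m'+1)}{N^2}\Big)^{O(\delta)},$$
*uniformly over all $N,r,m,m'$ satisfying*
$$|2\pi r/N-k|\le\delta,\qquad m+m'+1\le\delta N. \tag{1.2}$$

### 1.2. Threshold singularities

Summing over the sizes gives our main result.

**Theorem 1.2.** *Let $c>0$, $\kappa\in\{-1,0,1\}$ and $k\in(0,2\pi)\setminus\mathcal X$, and let $r_N$ be integers with $2\pi r_N/N\to k$. If $\omega<\varepsilon(k)$, then $S_N(r_N,\omega)=0$ for large $N$. Moreover, there is $C_\kappa(k)\in(0,\infty)$ such that*
$$\lim_{t\downarrow0}\ \limsup_{N\to\infty}\ \big|t^{-\gamma}S_N(r_N,\varepsilon(k)+t)-C_\kappa(k)\big|=0 .$$

The constant is given in (5.1). We do not know whether $\mathcal X$ can be removed from this statement. We do not treat the singularities predicted inside the continuum, such as the one along the type I branch.

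### 1.3. Nonlinear Luttinger liquids

Threshold singularities of Bose liquids were predicted from an effective mobile impurity model [KPKG], and the exponents (1.1) were obtained in this way in [IG]. Amplitudes were proposed in [SPCI]. For the Calogero–Sutherland model, the exponents can be read from an explicit formula for the structure factor [Pus]. The impenetrable gas $c=\infty$ reduces to free fermions, and its dynamical correlations are Fredholm determinants; see [GKMW] for recent work.

For finite $c$, the closest work is that of Kitanine, Kozlowski, Maillet, Slavnov and Terras [KKMST1, KKMST2]. They recovered (1.1) by a formal summation of form factors, based on the identity (2.1) below. The large-volume behaviour of a field form factor with a fixed number of particles and holes is computed in [Koz1]. Kozlowski's asymptotic analyses of correlation functions, for this model [Koz2] and for the edge singularities of the XXZ chain [Koz3], assume the convergence of certain series. To our knowledge, no unconditional proof of the threshold law was available for any finite $c$.

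### 1.4. On the order of the limits

In Theorem 1.2 the volume tends to infinity first. The relevant partitions therefore have size of order $tN$, and asymptotics for a fixed excitation do not suffice.

There is a further difficulty. Each form factor carries a power of $N$ whose exponent depends on the state and differs from its threshold value by $O(t)$. Freezing this exponent, as the formal summation does, changes individual terms by the unbounded factor $N^{O(t)}$. Proposition 2.4 shows that these errors compensate in the sum.

### 1.5. Organisation of the paper

Section 2 treats $z$-measures whose parameter depends on the partition. Section 3 proves a domination lemma for the Bethe energies and describes the states near the threshold. Section 4 estimates their form factors uniformly, and Section 5 proves the two theorems. A lemma on Fredholm determinants is given in the Appendix.

## 2. $z$-Measures on partitions

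### 2.1. Definitions and main properties

Let $\mathbb Y_m$ be the set of partitions of $m$. For a box $\square$, let $\mathrm{ct}(\square)$ be its content (column minus row) and $\mathrm{hk}(\square)$ its hook length. Let $\mathrm{rk}(\alpha)$ be the number of boxes of content $0$, and set
$$P_\alpha(z)=\prod_{\square\in\alpha}\Big(\frac{z+\mathrm{ct}(\square)}{\mathrm{hk}(\square)}\Big)^2 .$$
The *restriction* $\alpha^{(l)}$ is the random shape filled by the entries at most $l$ of a uniform standard tableau of shape $\alpha$. Successive restrictions form a Markov chain.

**Theorem 2.1** ([KOV, BO]). *For $z,z'\in\mathbb C$,*
$$\sum_{\alpha\in\mathbb Y_m}\prod_{\square\in\alpha}\frac{(z+\mathrm{ct}(\square))(z'+\mathrm{ct}(\square))}{\mathrm{hk}(\square)^2}=b_m(zz'). \tag{2.1}$$
*For real $z\neq0$, the probability measures $M_m^z(\alpha)=P_\alpha(z)/b_m(z^2)$ are coherent: if $\alpha$ has law $M_m^z$ and $l\le m$, then $\alpha^{(l)}$ has law $M_l^z$.*

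**Lemma 2.2.** *Let $I\subset\mathbb R\setminus\{0\}$ be a compact interval of positive length, and let $L=\log(m+2)$. With $C=C(I)$ and sums over $\mathbb Y_m$,*
$$\sum_\alpha\sup_IM_m^z(\alpha)\le CL,\qquad \sum_\alpha\sup_I|\partial_zM_m^z(\alpha)|\le CL^2,\qquad \sum_\alpha\mathrm{rk}(\alpha)\sup_IM_m^z(\alpha)\le CL^2 .$$

*Proof.* By (2.1), $\sum_\alpha|P_\alpha(\zeta)|=b_m(|\zeta|^2)$. If the distance from $\zeta$ to $I$ is at most a small multiple of $1/L$, then
$$|b_m(\zeta^2)|\ge b_m(\operatorname{Re}\zeta^2)\ge b_m(|\zeta|^2)/C .$$
Cauchy's formula gives $\sum_\alpha|\partial_z^iM_m^z(\alpha)|\le CL^i$ on $I$ for $i\le2$. The first two bounds follow from $\sup_I|f|\le|I|^{-1}\int_I|f|+\int_I|f'|$.

Next fix $R>\max_I|z|$. If $|\zeta|=R$, a box-by-box comparison gives $2^{\mathrm{rk}(\alpha)}|P_\alpha(\zeta)|\le|P_\alpha(\operatorname{Re}\zeta+2iR)|$. Cauchy's formula on this circle then yields
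$$\sum_\alpha2^{\mathrm{rk}(\alpha)}\sup_IM_m^z(\alpha)\le(m+2)^{C_1}.$$
Hence the terms with $\mathrm{rk}(\alpha)>2C_1\log_2(m+2)$ contribute $O(1)$ to the third sum. The first bound controls the other terms. ∎

### 2.2. Deviation inequalities

For $\alpha\in\mathbb Y_m$, let $\rho_\alpha$ be the empirical distribution of the numbers $\mathrm{ct}(\square)/m$, and put
$$Y(\alpha)=\frac1m\sum_{\square\in\alpha}\log\frac m{1+|\mathrm{ct}(\square)|}\ \ge0 .$$
We set $\rho_\varnothing=\delta_0$ and $Y(\varnothing)=0$. Define a pseudometric on the set of all partitions by
$$d(\alpha,\alpha')=\sup\big\{|\rho_\alpha(f)-\rho_{\alpha'}(f)|:\ f\in C^2[-1,1],\ |f'|\le1,\ |f''|\le1\big\}.$$

The next lemma is a quantitative law of large numbers in the spirit of [VK]. The averaging of transpositions in its proof comes from the approach to Thoma's theorem in [Oko].

**Lemma 2.3.** *For every partition $\alpha$, every $l\ge1$ and every $1$-Lipschitz $f$,*
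$$\mathbb E|\rho_{\alpha^{(l)}}(f)-\rho_\alpha(f)|\le Cl^{-1/6},\qquad \mathbb E\,d(\alpha^{(l)},\alpha)\le Cl^{-1/6},$$
*where $C$ is an absolute constant.*

*Proof.* We may assume that $f(0)=0$, that $l$ is large, and that $l\le m=|\alpha|$. Let $\tau$ be the normalised trace of the irreducible representation $\alpha$ of $\mathfrak S_m$, and $\|\cdot\|_2$ the associated norm. Under $\tau$, the Jucys–Murphy elements $J_j=\sum_{i<j}(i\,j)$ have the joint law of the successive contents of a uniform standard tableau.

Put $q=\lfloor l^{2/3}\rfloor$. For $j>2q$, let $A_j$ and $A'_j$ be the averages of $(i\,j)$ over $i\le q$ and over $q<i\le2q$. Since $\tau((i\,j)(i'\,j))$ takes the same value for all $i\ne i'$, we have $\|\sum a_i(i\,j)\|_2^2\le2\sum a_i^2$ whenever $\sum a_i=0$. Thus $J_j/(j-1)$ is within $\sqrt{2/q}$ of both $A_j$ and $A_j'$.

For distinct $j,j'>2q$, the function $g(u,u')=\tau(f(uA_j)f(u'A'_{j'}))$ on $[0,1]^2$ does not depend on $j,j'$, by conjugation. The map $B\mapsto f(B)$ is $1$-Lipschitz for $\|\cdot\|_2$ on self-adjoint matrices. So $g$ is Lipschitz, and for $p,p'\in\{l,m\}$,
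$$\mathbb E\big[\rho_{\alpha^{(p)}}(f)\rho_{\alpha^{(p')}}(f)\big]=\frac1{pp'}\sum_{j\le p,\,j'\le p'}\tau\big(f(J_j/p)f(J_{j'}/p')\big)=\iint g+O(q^{-1/2}+q/l).$$
Expanding the square gives $\mathbb E|\rho_{\alpha^{(l)}}(f)-\rho_\alpha(f)|^2=O(l^{-1/3})$. The second bound follows from the first and from
$$f(x)=f(-1)+f'(-1)(x+1)+\int_{-1}^1f''(u)(x-u)_+\,du. \qquad ∎$$

**Proposition 2.4.** *Let $I_\pm$ be intervals as in Lemma 2.2, and let $\delta\le1$. Let $z_\pm:\mathbb Y_m\times\mathbb Y_{m'}\to I_\pm$ be $\delta$-Lipschitz for $d(\alpha,\alpha')+d(\beta,\beta')$. For $|\theta|\le1/8$,*
$$\sum_{\alpha,\beta}M_m^{z_+(\alpha,\beta)}(\alpha)\,M_{m'}^{z_-(\alpha,\beta)}(\beta)\,e^{\theta(Y(\alpha)+Y(\beta))}=1+O(\delta+|\theta|),$$
*with a constant depending only on $I_\pm$.*

*Proof.* *Step 1: total mass.* Extend $z=(z_+,z_-)$ to all pairs of partitions, with the same ranges and Lipschitz constants. On pairs $\mathbf a=(\alpha,\beta)$ of sizes $(m\wedge l,m'\wedge l)$, define
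$$\mathbf M_l^z=M^{z_+}_{m\wedge l}\otimes M^{z_-}_{m'\wedge l},\qquad \mathbb Q_l(\mathbf a)=\mathbf M_l^{z(\mathbf a)}(\mathbf a).$$
The measure $\mathbb Q_1$ has mass one. For large $l$, $\mathbb Q_l$ is the measure $\mathbb Q$ appearing in the statement.

Let $\pi_l$ be the kernel that restricts both partitions independently to level $l$. Coherence, applied with the parameter $z(\mathbf a')$, gives
$$(\mathbb Q_{2l}\pi_l-\mathbb Q_l)(\mathbf a')=\sum_{\mathbf a}\pi_l(\mathbf a,\mathbf a')\big(\mathbf M_{2l}^{z(\mathbf a)}(\mathbf a)-\mathbf M_{2l}^{z(\mathbf a')}(\mathbf a)\big).$$
By Lemmas 2.2 and 2.3, the $\ell^1$ norm of this difference is at most $C\delta\,l^{-1/6}\log^3(l+2)$. Summing over dyadic scales, we get for every power $l$ of two
$$\|\mathbb Q\pi_l-\mathbb Q_l\|_1\le C\delta\,l^{-1/7}. \tag{2.2}$$
In particular, $\mathbb Q$ has mass $1+O(\delta)$.

*Step 2: small contents.* Let $1/m\le u\le1$ and $f(x)=(2-|x|/u)_+$. Choose a power of two $l\in[u^{-12},2u^{-12}]$. A diagonal of $\alpha$ has at most $\mathrm{rk}(\alpha)$ boxes, so $\rho_\alpha(f)\le10u\,\mathrm{rk}(\alpha)$ when $|\alpha|\ge1/u$. Lemma 2.3, (2.2) and Lemma 2.2 give
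$$\mathbb Q\big(\rho_\alpha[-u,u]\big)\le\mathbb Q_l\big(\rho_\alpha(f)\big)+Cu\le Cu\log^3(2/u).$$
By Jensen's inequality, $e^{Y(\alpha)/2}\le\int(|x|+1/m)^{-1/2}\rho_\alpha(dx)$. A dyadic decomposition in $|x|$ now shows that $\mathbb Q(e^{Y(\alpha)/2})\le C$, and the same holds for $\beta$. We conclude with
$$|e^{\theta(Y+Y')}-1|\le C|\theta|\,(e^{Y/2}+e^{Y'/2}). \qquad ∎$$

## 3. Bethe states and the dual of $\mathrm U(n)$

From now on, constants may depend on $c$ and $k$.

### 3.1. Definition of the Bethe states

For $u\in\mathbb R^n$, define
$$\xi_u(x)=\frac1{2\pi}\Big(Nx+\sum_a\vartheta(x-u_a)\Big)+\frac{n+1}2,\qquad B(u)_a=\xi_u(u_a).$$
With $\chi=1+4/c$, we have $N\le2\pi\xi_u'\le\chi N$. The Jacobian of $2\pi B$ is the Gaudin matrix $G(u)$:
$$(Gx)_a=Nx_a+\sum_{a'}q_{aa'}(x_a-x_{a'}),\qquad q_{aa'}=\vartheta'(u_a-u_{a'}).$$
Thus $B$ is the gradient of a uniformly convex function, hence a diffeomorphism [YY]. The matrix $NG^{-1}$ is doubly stochastic, and this remains true if $G$ is first averaged along a segment. Therefore
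$$\|u-u'\|_p\le\frac{2\pi}N\|B(u)-B(u')\|_p,\qquad p\in\{1,\infty\}. \tag{3.1}$$

A highest weight $s$ has *labels* $y_a=a+s_a$ and *roots* $u=B^{-1}(y)$. The associated Bethe function $\Psi_s$ has energy $E(s)=\sum u_a^2$ [LL]. These functions form an orthogonal basis [Dor].

### 3.2. From highest weights to partitions

The Casimir number is given by $n\,c_2(s)=\sum s_a^2+\sum_{a<a'}(s_{a'}-s_a)$. The next two statements play the role of the domination lemma of [LM].

**Lemma 3.1** (Domination lemma). *If $\sum s_a=r\in[0,n]$, then*
$$E(s)-E(\mathbf e_r)\ge\Big(\frac{2\pi}{\chi N}\Big)^2n\,\big(c_2(s)-c_2(\mathbf e_r)\big).$$

*Proof.* Let $y$ be a real increasing vector. Then $u=B^{-1}(y)$ is increasing and $\nabla_yE=4\pi G^{-1}u$. The matrix $\Pi=\chi N-G$ has nonnegative entries and row sums $4N/c$. Moreover,
$$\begin{aligned}(\Pi x)_{a+1}-(\Pi x)_a={}&\Big(\frac{4N}c-\sum_{i\le a}q_{a+1,i}-\sum_{i>a}q_{ai}\Big)(x_{a+1}-x_a)\\&+\sum_{i<a}(q_{ai}-q_{a+1,i})(x_a-x_i)+\sum_{i>a+1}(q_{a+1,i}-q_{ai})(x_i-x_{a+1}).\end{aligned}$$
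Since $\vartheta'(x)$ is at most $2/c$ and decreases with $|x|$, all three coefficients are nonnegative. So $\Pi$ preserves nondecreasing vectors. From $G^{-1}=\sum_{i\ge0}\Pi^i/(\chi N)^{i+1}$ we deduce that
$$G^{-1}u-u/(\chi N)\ \text{ is nondecreasing.} \tag{3.2}$$
The vector $u-2\pi y/(\chi N)$ is also nondecreasing. Hence so is the gradient of $E-(2\pi/\chi N)^2\sum y_a^2$.

The last $l$ entries of $s$ have sum at least $\min(l,r)$. Thus $s-\mathbf e_r$ has zero sum and nonnegative tail sums. By Abel summation, $E-(2\pi/\chi N)^2\sum y_a^2$ is nondecreasing along the segment from $\mathbf e_r$ to $s$. Finally, $\sum y_a^2-nc_2(s)$ depends only on $n$ and $r$. ∎

**Proposition 3.2.** *Fix $\tau>0$. Let $\tau n\le r\le(1-\tau)n$ and $\sum s_a=r$. Then $t=E(s)-E(\mathbf e_r)$ is nonnegative. If $t\le t_0(c,\tau)$, then $s=s(\alpha,\beta)$ for a unique pair with $|\alpha|+|\beta|\le C(c,\tau)\,tN$.*

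*Proof.* Write $s=s_1\mathbf e_n+\sum_l\mathbf e_{i_l}$ with $0<i_l<n$, so that $\sum i_l\equiv r$ modulo $n$. Let $\|i\|=\operatorname{dist}(i,n\mathbb Z)$, and let $g$ be the $n$-periodic function equal to $i(n-i)$ on $[0,n]$. Direct computation gives
$$g(i)+g(i')-g(i+i')\ge2\|i\|\,\|i'\|.$$
Since $\sum s_a^2\ge r$, every partial sum $S$ of the $i_l$ satisfies
$$\Delta:=n\big(c_2(s)-c_2(\mathbf e_r)\big)\ge\sum_lg(i_l)-g(r)\ge2\|S\|\,\|r-S\|.$$
By Lemma 3.1, $t\ge0$ and $\Delta\le CtN^2$.

One of $\|S\|$ and $\|r-S\|$ is at least $\tau n/2$, so the other is at most $\eta=\Delta/(\tau n)$. The partial sums run from $0$ to $r$ modulo $n$. Hence some term $i_*$ satisfies $\|i_*-r\|\le2\eta$. As $g$ is $n$-Lipschitz and $g(i)\ge n\|i\|/2$, the remaining terms satisfy
$$\sum\|i_l\|\le2\Delta/n+4\eta\le CtN .$$
Take those with $i_l\le n/2$ as the column lengths of $\alpha$, and the numbers $n-i_l$ for the others as the column lengths of $\beta$. Then $s$ equals $\mathbf e_{i_*}+(-\beta_1,\dots,\alpha_1)$ up to a multiple of $\mathbf e_n$. For small $t$, comparing sums shows that this multiple is zero and that $i_*=r-|\alpha|+|\beta|$. The pair is read from the two ends of $s$, which gives uniqueness. ∎

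The labels of $s(\alpha,\beta)$ are obtained as follows. Start from $\{1,\dots,n+1\}\setminus\{y_*\}$, where $y_*=n+1-r+|\alpha|-|\beta|$, and add the boxes one at a time. A box of $\alpha$ moves a label from $n+1+\mathrm{ct}(\square)$ one step to the right. A box of $\beta$ moves a label from $1-\mathrm{ct}(\square)$ one step to the left.

### 3.3. Energies and shift function

Until the end of Section 4, we assume (1.2) with $m=|\alpha|$, $m'=|\beta|$ and $\delta$ small. Limits are taken as $\delta\to0$, uniformly in the other parameters.

Let $X(x)=\frac1{2\pi}\int_{-Q}^xZ$ and $\Lambda=X^{-1}$. Integrating the equation for $Z$ gives
$$x+\int_0^1\vartheta(x-\Lambda(t))\,dt=2\pi X(x)-\pi. \tag{3.3}$$
Consider real labels with $\sum|y_a-a|\le2N$, and put $t_a=(y_a-\frac{1+\kappa}2)/N$. By (3.3), $B$ maps $(\Lambda(t_a))_a$ to $y+O(1)$. So (3.1) gives, for smooth $f$,
$$u_a=\Lambda(t_a)+O(1/N),\qquad \sum_af(u_a)=\frac N{2\pi}\int_{-Q}^QfZ+O(1). \tag{3.4}$$

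**Lemma 3.3.** *Let $W=Z_1/Z$ and $a_\pm=4\pi(W(Q)\mp W(h))$. Then $a_\pm>0$, and*
$$E(s(\alpha,\beta))-E(0)=\varepsilon(k)+\frac{a_+|\alpha|+a_-|\beta|}N+O\big(\delta^2+|2\pi r/N-k|+1/N\big).$$

*Proof.* By (3.4) and the equations for $Z$ and $Z_1$, the matrix $G$ maps $(W(u_a)/N)_a$ to $u+O(1/N)$. Hence
$$\partial E/\partial y_a=4\pi(G^{-1}u)_a=4\pi W(\Lambda(t_a))/N+O(N^{-2}).$$
By (3.2), the odd function $W$ is strictly increasing on $[-Q,Q]$, so $a_\pm>0$.

Integrating the gradient gives $E(\mathbf e_{r'})-E(0)=\varepsilon(2\pi r'/N)+O(1/N)$. It also shows that each box adds $(4\pi W(Q)+O(\delta))/N$. Take $r'=r-|\alpha|+|\beta|$ and use $\varepsilon'(k)=2W(h)$. ∎

Let $\lambda\in\mathbb R^N$ be the roots of $\Psi$, and $\mu\in\mathbb R^n$ those of $s(\alpha,\beta)$. Define
$$\sigma=\sum_j\delta_{\lambda_j}-\sum_a\delta_{\mu_a},\qquad F(x)=\xi_\lambda(x)-\xi_\mu(x)=\frac{\sigma(\vartheta(x-\cdot))}{2\pi}-\frac\kappa2 .$$
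Their limits will be
$$F_h=\varphi_h-(1+\kappa)\varphi_Q,\qquad \sigma_h(f)=f(h)-(1+\kappa)f(Q)-\int_{-Q}^Qf'F_h .$$

**Lemma 3.4.** *All the roots lie in $J=[-Q-C\delta,Q+C\delta]$, and*
$$\sigma(f)=\sigma_h(f)+O(\delta\|f\|_{C^2(J)}).$$
*Consequently, on compact subsets of $\{|\operatorname{Im}z|<c\}$, we have $F=F_h+O(\delta)$, and both $\xi_\lambda/N$ and $\xi_\mu/N$ equal $X+O(1/N)$.*

*Proof.* The midpoint rule and (3.1) give $\lambda_j=\Lambda((j-\frac12)/N)+O(N^{-2})$. Hence $\sum f(\lambda_j)=\frac N{2\pi}\int fZ+O(1/N)$.

For the labels of $\mathbf e_r$, the same rule gives
$$\sum_af(\Lambda(t_a))=\frac N{2\pi}\int fZ+\varpi(f)+O(\delta),\qquad \varpi=\big(1+\tfrac\kappa2\big)\delta_Q+\tfrac\kappa2\delta_{-Q}-\delta_h .$$
The function $\Phi=F_h+\kappa/2$ solves $2\pi(1-T)\Phi(x)=-\varpi(\vartheta(x-\cdot))$. By Taylor expansion, $B$ therefore maps the vector
$$\Lambda(t_a)+\frac{2\pi}N\,\frac\Phi Z(\Lambda(t_a))$$
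to $y+O(\delta)$. By (3.1), this vector is within $O(\delta/N)$ of the roots of $\mathbf e_r$. For these roots we obtain
$$\sigma(f)=-\varpi(f)-\int f'\Phi+O(\delta)=\sigma_h(f)+O(\delta).$$
Passing from $\mathbf e_r$ to $s(\alpha,\beta)$ moves the roots by $O(\delta)$ in $\ell^1$, again by (3.1). The last assertions follow by taking $f=\vartheta(z-\cdot)$. ∎

**Lemma 3.5.** *We have $\nu_+=F_h(Q)+1+\kappa$ and $\nu_-=-F_h(-Q)$. On $[-Q,Q]$, we have $0<\varphi_Q<1$, and also $0<|F_h|<1$ when $h<Q$ is close to $Q$. The set $\mathcal X_0$ of those $k$ for which one of $F_h(Q)$, $F_h(-Q)$, $F_h(h)$ is an integer is finite.*

*Proof.* The first claim rests on an identity of [KS], which we rederive. The function $\Phi_0=\varphi_Q-\frac12$ solves $4\pi(1-T)\Phi_0=\vartheta(x-Q)+\vartheta(x+Q)$, so it is odd. With $\nu=\varphi_Q(-Q)$, differentiation gives
$$2\pi(1-T)\Phi_0'=\nu\,\big(\vartheta'(x-Q)+\vartheta'(x+Q)\big).$$
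Integrating against $Z$ yields $1-2\nu=2\nu(Z(Q)-1)$. Thus $\nu=1/(2\sqrt K)$, and $\varphi_Q$ increases from $\nu$ to $1-\nu$. The formulas for $\nu_\pm$ follow.

If $\kappa=\pm1$, then $F_Q=-\kappa\varphi_Q$. If $\kappa=0$, then $F_h=\varphi_h-\varphi_Q$ is positive and tends to zero as $h\uparrow Q$. This proves the bound on $F_h$. Finally, the three functions defining $\mathcal X_0$ are analytic in $h$ near $[-Q,Q]$, and by that bound none is identically an integer. ∎

## 4. Asymptotics of the form factors

In this section $k\notin\mathcal X_0$. We write $f[z,x]=(f(z)-f(x))/(z-x)$, and $\Delta(u)$ for the Vandermonde product. Set
$$F_j=F(\lambda_j),\qquad x_j=\xi_\mu(\lambda_j)=j-F_j,\qquad z_+=F_N+1+\kappa,\qquad z_-=-F_1 .$$
By Lemmas 3.4 and 3.5, $z_\pm=\nu_\pm+O(\delta)$.

Let $U$ be the $\eta$-neighbourhood of $[-Q,Q]$ in $\mathbb C$, where $\eta<c/4$ is so small that $\operatorname{Re}Z>0$ on $\overline U$. Since $U$ is convex, the divided differences of $X$, $\xi_\lambda$ and $\xi_\mu$ have positive real part on $\overline U^2$. Fix three small disjoint closed discs in $U$, centred at $-Q,h,Q$, on which $F_h$ takes no integer value. Let $\mathcal C$ be the union of their boundaries.

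### 4.1. The determinant formula

Put
$$R(z)=\frac{\prod_a(z-\mu_a)}{\prod_j(z-\lambda_j)},\qquad w_j=\operatorname*{Res}_{\lambda_j}R,\qquad D(z)=\frac{R(z-ic)-R(z+ic)}i,$$
and $\mathcal A(x,x')=\vartheta'(x-x')-\mathbf 1_{\kappa\le0}$.

**Theorem 4.1** ([Kor, Sla, KKS, CCS, Koz1]). *If no $\lambda_j$ equals a $\mu_a$, then*
$$|\mathcal F|^2=\frac{\Theta^2}{\det G(\lambda)\det G(\mu)}\cdot\frac{\prod_{j<l}((\lambda_j-\lambda_l)^2+c^2)}{\prod_{a<a'}((\mu_a-\mu_{a'})^2+c^2)}\cdot\frac{\Delta(\lambda)^2\Delta(\mu)^2}{\prod_{j,a}(\lambda_j-\mu_a)^2},$$
*where $\Theta=\det\big(D(\lambda_j)\delta_{jl}-w_j\mathcal A(\lambda_j,\lambda_l)\big)_{j,l\le N}$.*

This combines the norm formula of [Kor] with [Sla] for $\kappa=0$, with [CCS, (38)–(41)] for $\kappa=-1$, and with [Koz1, Theorem 2.2] for $\kappa=1$. The last reference also justifies the passage from the lattice to the continuum.

For $\kappa\le0$ the sources use a slightly different determinant. Let $\mathcal L=(D(\lambda_j)\delta_{jl}-w_j\vartheta'(\lambda_j-\lambda_l))$ and $v_l=\vartheta'(\lambda_N-\lambda_l)$. In place of $\Theta$ they have $\pm(\sum w_j)\det(\mathcal L+wv^{\mathsf T})/D(\lambda_N)$. Since $\mathcal Lw=0$ and $\mathbf 1^{\mathsf T}\mathcal L=0$, the adjugate of $\mathcal L$ is $\tau w\mathbf 1^{\mathsf T}$ for a scalar $\tau$. Both expressions thus equal $\pm\tau(\sum w_j)^2$.

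As in [Sla, Koz1], we separate a smooth part from a discrete part. Let $\ell(z,x)=\log((z-x)^2+c^2)$. For real $x$, the argument of $R(x-ic)$ is $-\pi(F(x)+\kappa)$. Hence
$$D=\Upsilon\sin\pi F,\qquad \Upsilon(z)=2(-1)^{1+\kappa}e^{-\sigma(\ell(z,\cdot))/2}.$$
We factor $\prod D(\lambda_j)$ out of $\Theta$, write $\det G(u)=g(u)\prod_a2\pi\xi_u'(u_a)$, and change variables by $\xi_\mu$ in the last fraction of Theorem 4.1. Since $\sigma(1)=-\kappa$, this gives
$$|\mathcal F|^2=\Big(\frac c{2\pi}\Big)^\kappa\,\frac{e^{-\sigma\otimes\sigma\left(\ell/2+\log(\xi_\mu[\cdot,\cdot]/N)\right)}}{g(\lambda)g(\mu)}\prod_j\frac{\xi'_\mu(\lambda_j)}{\xi_\lambda'(\lambda_j)}\ \times\ N^{-\kappa^2}\,\mathcal D^2\,\mathcal S^2. \tag{4.1}$$
Here, with the notation of the Appendix,
$$\mathcal D=\operatorname{Det}(\mathcal A,\mathfrak m),\qquad \mathfrak m=\sum_j\frac{w_j}{D(\lambda_j)}\delta_{\lambda_j},\qquad \mathcal S=\bigg|\prod_j\frac{\sin\pi F_j}\pi\cdot\frac{\Delta(x)\Delta(y)}{\prod_{j,a}(x_j-y_a)}\bigg| .$$

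*The factor before the sign $\times$ in (4.1) has a positive finite limit.* Indeed, Lemma 3.4 applies to the exponential, one variable at a time. The product tends to $\exp(F_h(-Q)-F_h(Q))$ by (3.4). Finally, $g(\lambda)$ and $g(\mu)$ tend to $\det(1-T)>0$, by (3.4) and Lemma A.1.

**Remark 4.2.** If some $F_j$ is an integer, then $\lambda_j$ lies outside the three discs. So $x_j$ is a label, and $\lambda_j=\mu_a$ for some $a$. For fixed labels, this happens only at isolated values of $c$. Indeed, $\mu_a-\lambda_j$ is analytic in $c$, and as $c\to\infty$ it either has a nonzero limit or is equivalent to $4\pi r/(cN^2)$. The form factor and the expressions obtained below for $\mathfrak m$ and $\mathcal S$ are continuous in $c$. We may therefore derive these expressions assuming that no $F_j$ is an integer.

### 4.2. The Fredholm determinant

The difficulty here is that $F_h$ may cross integers on $[-Q,Q]$, so that $D$ vanishes there.

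**Proposition 4.3.** *The determinant $\mathcal D$ has a limit $\mathcal D_h$. This limit vanishes for only finitely many $k\notin\mathcal X_0$.*

*Proof.* *Step 1: a residue formula.* Define
$$\mathcal R(z,\theta)=V(z)\frac{\prod_a(\xi_\mu(z)-y_a)}{\prod_{j=1}^N(\xi_\mu(z)+\theta-j)},\qquad V(z)=\frac{\prod_j\xi_\lambda[z,\lambda_j]}{\prod_a\xi_\mu[z,\mu_a]} .$$
Then $R(z)=\mathcal R(z,F(z))$. Fix an integer $P>1+\sup|F_h(z)|$, where the supremum is over $z,h\in\overline U$, and set
$$\Xi(z,\theta)=\sum_{|p|\le P}\frac{(-1)^p\,\mathcal R(z,p)}{\pi(\theta-p)},\qquad \Omega(z,\theta)=\frac{\mathcal R(z,\theta)}{\sin\pi\theta}-\Xi(z,\theta).$$
The subtraction removes the poles in $\theta$ at the integers $|p|\le P$. So $\Omega(z,F(z))$ is regular at the zeros of $\sin\pi F$.

For an integer $p$, the poles of $\mathcal R(\cdot,p)$ occur where $\xi_\mu$ is an integer of $[1-p,N-p]$ that is not a label. These points are within $O(\delta)$ of $-Q$, $h$ or $Q$. For $f$ holomorphic in $U$ and continuous on $\overline U$, the residue theorem therefore gives
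$$\mathfrak m(f)=\frac1{2\pi i}\oint_{\partial U}\frac f\Upsilon\,\Omega(z,F(z))\,dz+\frac1{2\pi i}\oint_{\mathcal C}\frac f\Upsilon\,\Xi(z,F(z))\,dz. \tag{4.2}$$

*Step 2: convergence.* We have
$$N^\kappa V(z)=e^{\sigma(\log(\xi_\mu[z,\cdot]/N))}\prod_j\Big(1+\frac{F[z,\lambda_j]}{\xi_\mu[z,\lambda_j]}\Big).$$
By Lemma 3.4 and (3.4), this converges on $\overline U$ to a function $V_h(z)$ that is holomorphic in $(z,h)$. Likewise, $\Upsilon$ has a nonvanishing holomorphic limit. On $\partial U\cup\mathcal C$, each box multiplies $\mathcal R$ by $1+O(1/N)$. Hence
$$\mathcal R(z,\theta)\longrightarrow V_h(z)\,\frac{(X(z)-1)^{1+\kappa}}{X(z)-X(h)}\Big(\frac{X(z)-1}{X(z)}\Big)^\theta .$$
On $\partial U$, this holds uniformly for $|\theta|\le P+\frac12$, by a Riemann sum. On $\mathcal C$, it holds for integer $\theta$, because the product telescopes. The maximum principle in $\theta$ then shows that $\Omega$ converges on $\partial U$. Thus $\mathfrak m$ converges in norm to a functional $\mathfrak m_h$, and $\mathcal D\to\mathcal D_h=\operatorname{Det}(\mathcal A,\mathfrak m_h)$.

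In the limit, the first integral in (4.2) is holomorphic in $h$ on a connected neighbourhood of $[-Q,Q]$. The second is a sum of residues at $-Q,h,Q$. It is thus a finite combination of derivatives of $f$ at these points, and its coefficients are meromorphic in $h$ by Lemma 3.5. By Lemma A.1, $\mathcal D_h$ is meromorphic near $[-Q,Q]$. It remains to prove that it is not identically zero.

*Step 3: the limit $h\uparrow Q$.* By Lemma 3.4, $R$ converges off $[-Q,Q]$ to
$$R_h(z)=(z-Q)^\kappa\exp\Big(-\int_{-Q}^Q\frac{\zeta(y)}{z-y}\,dy\Big),\qquad \zeta=F_h+\mathbf 1_{(h,Q]} .$$
Let $D_h$ be the limit of $D$. For $h$ close to $Q$, it has no zero on the segment. Then $\mathfrak m_h(f)=\frac1{2\pi i}\oint fR_h/D_h$, on any contour in $U$ around the segment that encloses no zero of $D_h$. There are three cases.

- If $\kappa=-1$ and $h=Q$, then $\zeta=\varphi_Q$ takes values in $(0,1)$. So $R_Q$ maps the upper half-plane into the lower one, and it is the Cauchy transform of a probability measure $w$ on $[-Q,Q]$.
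- If $\kappa=1$, then $R_Q$ is the reciprocal of the preceding function. It has the form $z-a-\int(z-y)^{-1}w(dy)$, with $w$ a finite positive measure on $[-Q,Q]$.
- If $\kappa=0$, then $\zeta\ge0$ and $\int\zeta\to0$ as $h\uparrow Q$. Along a subsequence, $(1-R_h)/\int\zeta$ tends to the Cauchy transform of a probability measure $w$ on $[-Q,Q]$.

In each case we can use a fixed contour, and along a sequence $h\uparrow Q$ we obtain
$$\mathfrak m_h\longrightarrow\frac{w}{2c\mathbf 1_{\kappa=1}+\vartheta'*w}.$$
Suppose that the Fredholm determinant of this positive measure vanishes. Then some nonzero $f\in L^2(w)$ solves $(2c\mathbf 1_{\kappa=1}+\vartheta'*w)f=\int\mathcal A(\cdot,y)f(y)\,w(dy)$. Pairing with $f$ gives
$$\frac12\iint\vartheta'(x-y)|f(x)-f(y)|^2\,w(dx)w(dy)+\mathbf 1_{\kappa\le0}\Big|\int f\,dw\Big|^2+2c\mathbf 1_{\kappa=1}\int|f|^2dw=0 .$$
This forces $f=0$, a contradiction. ∎

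We define $\mathcal X$ as the union of $\mathcal X_0$ and the finite set of $k$ for which $\mathcal D_h=0$.

### 4.3. The discrete factor

**Proposition 4.4.** *There is $A'\in(0,\infty)$ such that*
$$\mathcal S^2=(A'+o(1))\,N^{\kappa^2-1-z_+^2-z_-^2}\,P_\alpha(z_+)P_\beta(z_-)\,e^{O(\delta(Y(\alpha)+Y(\beta)))}.$$

*Proof.* We keep the points $x_j$ fixed and build the labels in three steps. Note that $F_j=f(j/N)$, where $f(t)=F(\xi_\lambda^{-1}(Nt))$ converges in $C^2[0,1]$. Below, "conv" denotes a quantity with a finite limit.

*Step 1: the full block.* Take the labels $1,\dots,n+1$, and put $q=1+\kappa$ and $j'=N+1-j$. By the reflection formula, the corresponding value of $\mathcal S$ is
$$\mathcal S_0=\prod_{i=1}^q\Gamma(N+i)\ \prod_j\Big|\frac{\Gamma(j)\,\Gamma(j')}{\Gamma(j-F_j)\,\Gamma(j'+q+F_j)}\Big|\ \prod_{j<l}\Big(1-\frac{F_l-F_j}{l-j}\Big).$$
With $\psi_0=\Gamma'/\Gamma$, write
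$$\log|\Gamma(j)/\Gamma(j+u)|=-u\psi_0(j)-u^2/(2j)+e_j(u).$$
For bounded $u$ and large $j$, we have $e_j(u)=O(j^{-2})$. For fixed $j$ or $j'$, the argument $u$ tends to $\nu_-$ or $\nu_+$, which are not integers. So the sum of all the remainders converges.

The logarithm of the double product is $-\sum_jF_j(\psi_0(j)-\psi_0(j'))+\text{conv}$. The terms containing $\psi_0$ therefore add up to
$$-q\sum_j\psi_0(j)=-q(N\log N-N)+\text{conv}.$$
By Stirling's formula, these terms and the first product together give $\frac{q^2}2\log N+\text{conv}$. A Riemann sum gives $\sum_jF_j^2/j=F_1^2\log N+\text{conv}$, and similarly at the other end. Thus
$$\log\mathcal S_0^2=(q^2-z_+^2-z_-^2)\log N+\text{conv}.$$

*Step 2: the hole.* Removing the label $y_*$ multiplies $\mathcal S_0$ by $\prod_j|x_j-y_*|\big/\big(\Gamma(y_*)\Gamma(n+2-y_*)\big)$. With $F_*=F(\lambda_{y_*})$, this factor equals
$$\frac{|\sin\pi F_*|}\pi\cdot\frac{\Gamma(y_*+F_*)\,\Gamma(N+1-y_*-F_*)}{\Gamma(y_*)\,\Gamma(N+1-y_*+q)}\cdot\prod_j\Big(1-\frac{F_j-F_*}{j-y_*-F_*}\Big).$$
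Here $F_*\to F_h(h)\notin\mathbb Z$ and $y_*/N\to X(h)\in(0,1)$. The factor is therefore $N^{-q}e^{\text{conv}}$. Note that $q^2-2q=\kappa^2-1$.

*Step 3: the boxes.* Adding the boxes multiplies $\prod_a|y_a-y_*|$ by $1+O(\delta)$. It multiplies the Vandermonde product of $y\cup\{y_*\}$ by the dimension of the representation of $\mathrm U(n+1)$ with weight $(-\beta_1,\dots,\alpha_1)$. By the Weyl and hook-content formulas, this dimension is
$$\prod_{\square\in\alpha\sqcup\beta}\frac{n+1+\mathrm{ct}(\square)}{\mathrm{hk}(\square)}\ \prod_{i,l}\Big(1-\frac{\alpha_i\beta_l}{(n+2-i-l+\alpha_i)(n+2-i-l+\beta_l)}\Big).$$
The second product, taken over the nonzero parts, is $1+O(\delta^2)$.

Now consider a box of $\alpha$, which moves a label from $y=n+1+\mathrm{ct}(\square)$ to $y+1$. Through the denominator of $\mathcal S$, it contributes
$$\prod_j\Big|\frac{x_j-y}{x_j-y-1}\Big|=\frac{|z_++\mathrm{ct}(\square)|}{y+F_1}\prod_{j<N}\Big(1-\frac{F_{j+1}-F_j}{x_j-y}\Big)^{-1}.$$
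Since $F$ is bounded and $F_h(Q)\notin\mathbb Z$, we have $|x_j-y|\ge(1+|j-y|)/C$. The logarithm of the last product is therefore
$$\sum_{j<N,\ j\ne y}\frac{F_{j+1}-F_j}{j-y}+O\Big(\frac1N\Big)=O\Big(\frac1N\log\frac N{1+|\mathrm{ct}(\square)|}\Big).$$
For this bound, pair the terms $j=y\pm i$ whenever both occur. Each pair is $O(N^{-2})$, because $f''$ is bounded. The unpaired terms have $|j-y|\ge|\mathrm{ct}(\square)|-3$.

The denominator $y+F_1$ cancels the numerator $n+1+\mathrm{ct}(\square)$ up to a factor $1+O(1/N)$. Summed over the boxes of $\alpha$, the errors in the logarithm are
$$O\Big(\frac mN\Big(\log\frac Nm+Y(\alpha)\Big)\Big)=o(1)+O(\delta Y(\alpha)).$$
The boxes of $\beta$ are treated symmetrically, with $y=1-\mathrm{ct}(\square)$ and $x_1-y=z_-+\mathrm{ct}(\square)$. ∎

**Lemma 4.5.** *On $\mathbb Y_m\times\mathbb Y_{m'}$, the functions $z_\pm$ are $C\delta$-Lipschitz.*

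*Proof.* Let $y,\mu$ and $y',\mu'$ be the labels and roots attached to $(\alpha,\beta)$ and $(\alpha',\beta')$. The two states have the same hole $y_*$. Put $\tilde u_a=\xi_\mu^{-1}(y'_a)$ and
$$\mathcal E(x)=\sum_a\big(\vartheta(x-\tilde u_a)-\vartheta(x-\mu_a)\big).$$
The function $t\mapsto\vartheta(x-\xi_\mu^{-1}(Nt))$ has uniformly bounded derivatives up to order three. Moving the labels box by box, we see that $\mathcal E(x)$ is the difference between the values at the two pairs of an expression
$$\frac1N\sum_{\square\in\alpha}g_+\Big(\frac{\mathrm{ct}(\square)}N\Big)+\frac1N\sum_{\square\in\beta}g_-\Big(\frac{\mathrm{ct}(\square)}N\Big),\qquad\|g_\pm\|_{C^2}\le C .$$
Hence $\|\mathcal E\|_\infty\le C\delta\,(d(\alpha,\alpha')+d(\beta,\beta'))$.

Since $B(\tilde u)_a=y_a'+\mathcal E(\tilde u_a)/2\pi$, inequality (3.1) gives $\|\tilde u-\mu'\|_\infty\le\|\mathcal E\|_\infty/N$. Therefore $\|\xi_{\mu'}-\xi_\mu\|_\infty\le C\|\mathcal E\|_\infty$. Evaluating at $\lambda_1$ and $\lambda_N$ proves the lemma. ∎

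## 5. Proofs of the main theorems

### 5.1. Asymptotic decoupling

*Proof of Theorem 1.1.* By (4.1) and Propositions 4.3 and 4.4, there is $A\in(0,\infty)$ such that
$$|\mathcal F(s(\alpha,\beta))|^2=\frac{A+o(1)}N\cdot\frac{b_m(z_+^2)}{N^{z_+^2}}\cdot\frac{b_{m'}(z_-^2)}{N^{z_-^2}}\cdot M_m^{z_+}(\alpha)M_{m'}^{z_-}(\beta)\,e^{O(\delta(Y(\alpha)+Y(\beta)))}.$$
For $t$ in a compact subset of $(0,\infty)$,
$$\partial_t\log\big(N^{-t}b_m(t)\big)=\log\frac{m+1}N+O(1).$$
Since $z_\pm=\nu_\pm+O(\delta)$ and $\nu_\pm\neq0$, we may replace $z_\pm$ by $\nu_\pm$ in the second and third factors. The cost is a factor $((m+1)(m'+1)/N^2)^{O(\delta)}$.

By Lemma 4.5, Proposition 2.4 applies to the remaining factors, with $\theta=\pm C\delta$. Their sum over $(\alpha,\beta)$ is $1+O(\delta)$. ∎

### 5.2. The threshold law

*Proof of Theorem 1.2.* By Lemma 3.3, $E(\mathbf e_{r_N})-E(0)\to\varepsilon(k)$. The first assertion follows from Proposition 3.2.

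Fix a small $t>0$, put $\delta=C_0t$ with $C_0$ large, and let $N$ be large. By Proposition 3.2, every weight counted in $S_N(r_N,\varepsilon(k)+t)$ is $s(\alpha,\beta)$ for a unique pair satisfying (1.2). By Lemma 3.3, the set of pairs that are counted lies between the two sets
$$\{a_+|\alpha|+a_-|\beta|\le(t\pm Ct^2)N\}.$$

We apply Theorem 1.1 and let $N\to\infty$, using $b_m(p)\sim m^{p-1}/\Gamma(p)$. The lower and upper limits of $S_N$ then lie between two expressions of the form
$$\frac{A+o(1)}{\Gamma(\nu_+^2)\Gamma(\nu_-^2)}\iint_{\substack{u,u'>0\\ a_+u+a_-u'\le t'}}u^{p-1}u'^{\,p'-1}\,du\,du',$$
with $p=\nu_+^2+O(t)$, $p'=\nu_-^2+O(t)$ and $t'=t+O(t^2)$. This Dirichlet integral equals
$$\frac{\Gamma(p)\Gamma(p')}{\Gamma(1+p+p')}\cdot\frac{t'^{\,p+p'}}{a_+^p\,a_-^{p'}}.$$
Since $t^{O(t)}\to1$ as $t\downarrow0$, the theorem holds with
$$C_\kappa(k)=\frac{A}{\Gamma(1+\gamma)\,a_+^{\nu_+^2}\,a_-^{\nu_-^2}}. \tag{5.1}$$
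∎

## Appendix: Fredholm determinants of analytic functionals

Let $\mathcal H$ be the Banach space of functions holomorphic in $U$ and continuous on $\overline U$. For a kernel $\mathcal A$ holomorphic near $\overline U^2$ and $\mathfrak m\in\mathcal H^*$, set
$$\operatorname{Det}(\mathcal A,\mathfrak m)=\sum_{l\ge0}\frac{(-1)^l}{l!}\,\mathfrak m^{\otimes l}\big(\det(\mathcal A(z_i,z_j))_{i,j\le l}\big).$$
If $\mathfrak m=\sum m_j\delta_{x_j}$, this is $\det(\delta_{jl}-m_j\mathcal A(x_j,x_l))$. If $\mathfrak m$ is a positive measure on $[-Q,Q]$, it is the usual Fredholm determinant on $L^2(\mathfrak m)$.

**Lemma A.1.** *The map $\mathfrak m\mapsto\operatorname{Det}(\mathcal A,\mathfrak m)$ is entire on $\mathcal H^*$. Suppose that*
$$\mathfrak m_h=\mathfrak m_h^0+\sum_ia_i(h)\,\mathfrak d_{i,h},$$
*where $\mathfrak m_h^0$ is holomorphic in $h$, the sum is finite and the $a_i$ are meromorphic. Suppose also that each $\mathfrak d_{i,h}$ evaluates a derivative of order at most $L$ at one of the points $-Q,h,Q$. Then $\operatorname{Det}(\mathcal A,\mathfrak m_h)$ is meromorphic in $h$.*

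*Proof.* By the Hahn–Banach theorem, $\mathfrak m$ is represented by a measure of the same norm. Hadamard's inequality bounds the $l$-th term by $(\sqrt l\,\|\mathcal A\|_\infty\|\mathfrak m\|)^l/l!$. This gives the first claim.

The function $\det(\mathcal A(z_i,z_j))$ is divisible by $\Delta(z)^2$. It therefore vanishes to order $q(q-1)$ where $q$ variables coincide. If $q>L+1$, it is annihilated by any $q$ of the functionals $\mathfrak d_{i,h}$ based at the same point. Hence $\operatorname{Det}(\mathcal A,\mathfrak m_h)$ is a polynomial of degree at most $3(L+1)$ in the $a_i(h)$, with coefficients holomorphic in $h$. ∎

## References

[BO] A. Borodin and G. Olshanski, Distributions on partitions, point processes, and the hypergeometric kernel, *Comm. Math. Phys.* 211 (2000).

[CCS] J.-S. Caux, P. Calabrese and N. A. Slavnov, One-particle dynamical correlations in the one-dimensional Bose gas, *J. Stat. Mech.* (2007); arXiv:cond-mat/0611321.

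[Dor] T. C. Dorlas, Orthogonality and completeness of the Bethe Ansatz eigenstates of the nonlinear Schroedinger model, *Comm. Math. Phys.* 154 (1993).

[GKMW] F. Göhmann, K. K. Kozlowski, M. D. Minin and A. Weiße, Asymptotic analysis of the dynamical field-field correlation function of the impenetrable Bose gas, arXiv:2611.08350.

[Hal] F. D. M. Haldane, Effective harmonic-fluid approach to low-energy properties of one-dimensional quantum fluids, *Phys. Rev. Lett.* 47 (1981).

[IG] A. Imambekov and L. I. Glazman, Exact exponents of edge singularities in dynamic correlation functions of 1D Bose gas, *Phys. Rev. Lett.* 100 (2008).

[ISG] A. Imambekov, T. L. Schmidt and L. I. Glazman, One-dimensional quantum liquids: beyond the Luttinger liquid paradigm, *Rev. Mod. Phys.* 84 (2012).

[KKMST1] N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and V. Terras, Form factor approach to the asymptotic behavior of correlation functions in critical models, *J. Stat. Mech.* (2011); arXiv:1110.0803.

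[KKMST2] N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and V. Terras, Form factor approach to dynamical correlation functions in critical models, *J. Stat. Mech.* (2012).

[KKS] T. Kojima, V. E. Korepin and N. A. Slavnov, Determinant representation for dynamical correlation functions of the quantum nonlinear Schrödinger equation, *Comm. Math. Phys.* 188 (1997).

[Kor] V. E. Korepin, Calculation of norms of Bethe wave functions, *Comm. Math. Phys.* 86 (1982).

[KOV] S. Kerov, G. Olshanski and A. Vershik, Harmonic analysis on the infinite symmetric group. A deformation of the regular representation, *C. R. Acad. Sci. Paris* 316 (1993).

[Koz1] K. K. Kozlowski, On form factors of the conjugated field in the non-linear Schrödinger model, *J. Math. Phys.* 52 (2011); arXiv:1105.1052.

[Koz2] K. K. Kozlowski, Large-distance and long-time asymptotic behavior of the reduced density matrix in the non-linear Schrödinger model, *Ann. Henri Poincaré* 16 (2015); arXiv:1101.1626.

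[Koz3] K. K. Kozlowski, On singularities of dynamic response functions in the massless regime of the XXZ spin-1/2 chain, *J. Math. Phys.* 62 (2021).

[KPKG] M. Khodas, M. Pustilnik, A. Kamenev and L. I. Glazman, Dynamics of excitations in a one-dimensional Bose liquid, *Phys. Rev. Lett.* 99 (2007).

[KS] V. E. Korepin and N. A. Slavnov, The new identity for the scattering matrix of exactly solvable models, *Eur. Phys. J. B* 5 (1998).

[Lie] E. H. Lieb, Exact analysis of an interacting Bose gas. II, *Phys. Rev.* 130 (1963).

[LL] E. H. Lieb and W. Liniger, Exact analysis of an interacting Bose gas. I, *Phys. Rev.* 130 (1963).

[LM] T. Lemoine and M. Maïda, Gaussian measure on the dual of U(N), random partitions, and topological expansion of the partition function, arXiv:2405.08393.

[Oko] A. Okounkov, Thoma's theorem and representations of the infinite bisymmetric group, *Funct. Anal. Appl.* 28 (1994).

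[Pus] M. Pustilnik, Dynamic structure factor of the Calogero–Sutherland model, *Phys. Rev. Lett.* 97 (2006).

[Sla] N. A. Slavnov, Nonequal-time current correlation function in a one-dimensional Bose gas, *Theor. Math. Phys.* 82 (1990).

[SPCI] A. Shashi, M. Panfil, J.-S. Caux and A. Imambekov, Exact prefactors in static and dynamic correlation functions of one-dimensional quantum integrable models, *Phys. Rev. B* 85 (2012).

[VK] A. M. Vershik and S. V. Kerov, Asymptotic theory of characters of the symmetric group, *Funct. Anal. Appl.* 15 (1981).

[YY] C. N. Yang and C. P. Yang, Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction, *J. Math. Phys.* 10 (1969).
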